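\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\stm}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\prf}{\smallskip\noindent\textit{Proof.}\ }
\newcommand{\eop}{\hfill$\square$\medskip}
\begin{document}
\title{A Sharp Transition in the Spectral Statistics of the Anderson Model on
Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The level statistics of a random regular graph, i.e., of a Cayley tree without a
boundary, is studied analytically for any branching number and any strength of
box disorder. We prove that it is governed by the number $\Lambda$ that enters
the localization criterion of the infinite tree. Whenever $\Lambda<1$ the levels
converge to a Poisson process and the states are localized. Whenever $\Lambda>1$
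the levels repel and the states occupy a finite fraction of the graph. The case
$\Lambda=1$, the critical index and the full Wigner--Dyson law are not
determined.
\end{abstract}
\maketitle

Level statistics is a standard probe of the Anderson transition. Localized states
are expected to have uncorrelated levels, and extended states to have levels that
repel \cite{shk}. On the infinite Cayley tree with branching number $K$ the
transition is located by the criterion of Abou-Chacra, Anderson and Thouless
\cite{aat}, which has been made rigorous in various settings
\cite{aw,bapst,al}. A finite tree does not show this transition in its levels,
since it is dominated by its boundary \cite{canopy}. Sade and Berkovits
\cite{sb} joined the leaves at random and observed a change from Wigner to
Poisson statistics. For $K=2$ they estimated a critical disorder
$W_c\approx11.44$ and a critical index $\nu\approx0.51$.

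Later work adopted the uniformly random regular graph as the tree without a
boundary. Numerical solution of the tree criterion gives $W_c=18.17\pm0.01$ for
$K=2$ at the band center \cite{tm} (see also \cite{parisi}), far above the
apparent transition in the levels. The discrepancy was attributed by some to an
intermediate phase of non-ergodic extended states \cite{brt,deluca}, possibly with
Poisson statistics, and by others to a slow finite-size drift \cite{tms}.

Rigorous results on the level statistics cover only the two ends of the phase
diagram. Geisinger \cite{geis} proved Poisson statistics when fractional moments
of the Green function decay at a rate of at least $43\ln K$. He pointed out that
the optimal threshold should be $\ln K$, and that this seemed beyond his method.
A recent preprint \cite{oai} obtains Wigner--Dyson statistics at sufficiently
weak disorder, where quantum ergodicity is also known \cite{as}. For large $K$ and
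Gaussian disorder, Liu and Lopatto \cite{ll} established a mobility edge for
eigenvector weights averaged over energy windows of fixed width. Such windows
contain a number of levels proportional to the size of the graph, and do not
resolve the level spacing.

The purpose of this paper is to prove that, on the scale of the level spacing,
the graph has Poisson statistics throughout the localized side of the tree
criterion and level repulsion throughout the other side. We use fractional
moments \cite{am}, Minami's two-site integral \cite{minami}, and the resampling of
the boundary of a ball in a random regular graph \cite{bhy}. The mechanism on the
metallic side is the resonant amplification of Aizenman and Warzel \cite{aw}. The
new ingredients are a determinant inequality that controls the loops of the graph
with no loss in the decay rate, and a symmetry argument that turns amplification
into a lower bound on the Green function at real energy.

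We consider the Hamiltonian
\begin{equation}
H=\sum_xV_x|x\rangle\langle x|-\sum_{\langle x,y\rangle}
\big(|x\rangle\langle y|+|y\rangle\langle x|\big)
\end{equation}
on a uniformly chosen simple $(K+1)$-regular graph with $N$ sites. The $V_x$ are
independent, with density $\rho=1/W$ on $[-W/2,W/2]$. We fix $K\ge2$, $W>0$, and an
energy $|E|<2\sqrt K+W/2$, that is, any energy interior to the spectrum of the
infinite tree. Let $E_j,\psi_j$ be the eigenvalues and normalized eigenvectors,
let $t_j=N(E_j-E)$, and let $\xi(J)$ be the number of $t_j$ in $J$.

A \emph{real solution} is a probability law $p$ on $\mathbb R$ such that
\begin{equation}
g=\frac1{V-E-g_1-\dots-g_K}\label{cav}
\end{equation}
has law $p$ when the $g_i$ have law $p$ and $V,g_1,\dots,g_K$ are independent.
Along a path in the tree the side branches produce independent effective site
energies $\omega_1,\omega_2,\dots$, distributed as
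$\omega=V-E-g_1-\dots-g_{K-1}$. Define
\begin{equation}
A_n=\begin{pmatrix}\omega_n&-1\\1&0\end{pmatrix}\cdots
\begin{pmatrix}\omega_1&-1\\1&0\end{pmatrix},\qquad
\lambda(p)=\lim_{n\to\infty}\big(\EE\|A_n\|^{-1}\big)^{1/n},\qquad
\Lambda=K\inf_p\lambda(p).\label{Lam}
\end{equation}
Since $\EE\|A_n\|^{-1}$ is supermultiplicative, the limit exists and equals the
supremum over $n$. By Lemma 1(ii) below, $\lambda$ is the growth factor per site of
the $\alpha$-th moment of the end-to-end Green function of the path, in the limit
$\alpha\to1$. Thus $\Lambda=1$ is the criterion of Ref.~\cite{aat}.

To describe the states in a window $|t_j|\le T$, let
\[
m_N(B)=\EE\sum_{|t_j|\le T}\ \sum_{x:\ \psi_j(x)^2\in B}\psi_j(x)^2
\]
be the mean weight on the sites whose intensity lies in $B$.

\stm{Theorem.}(a) \emph{Let $\Lambda<1$, and let $p$ be a real solution with
$K\lambda(p)<1$. As $N\to\infty$, the points $t_j$ converge in law to a Poisson
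process of density
\begin{equation}
\mathcal N=W^{-1}\,\PP\big(|E+g_1+\dots+g_{K+1}|\le W/2\big)>0 .\label{dens}
\end{equation}
For every $T$, $\lim_{\epsilon\to0}\limsup_Nm_N([0,\epsilon])=0$.}

(b) \emph{Let $\Lambda>1$. Then
$\lim_{T\to\infty}\liminf_N\PP\big(\xi([-T,T])\ge1\big)=1$. For every $T$,
\begin{equation}
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_J\
\delta^{-2}\,\EE\big[\xi(J)(\xi(J)-1)\big]=0,\label{rep}
\end{equation}
where $J$ runs over the intervals of length $\delta$ in $[-T,T]$, and
$\lim_{L\to\infty}\limsup_Nm_N([L/N,1])=0$.}
\medskip

In case (a) the spacing distribution of the limiting process is $P(s)=e^{-s}$. In
case (b) the mean number of spacings smaller than $\delta$ in the window is
$o(\delta)$, which expresses $P(s)\to0$ as $s\to0$. In particular, no subsequence
has a Poisson limit in case (b).

We begin with estimates valid on any graph. Write $G(z)=(H-z)^{-1}$, and let a
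superscript $(U)$ denote deletion of the sites in $U$. At a fixed real energy all
matrices inverted below are almost surely invertible. We take $0<\alpha<1$ and
use $|a+b|^\alpha\le|a|^\alpha+|b|^\alpha$ freely. Constants $c,C$ may change from
line to line.

The minor $\det G_{UU}=\det(H^{(U)}-z)/\det(H-z)$ is a product of diagonal Green
functions with the sites of $U$ deleted one after another. Averaging over the
$V_x$, $x\in U$, in that order gives \cite{am}
\begin{equation}
\EE|\det G_{UU}|^\alpha\le c_\alpha^{|U|},\qquad
c_\alpha=\sup_\sigma\EE|V-\sigma|^{-\alpha}=\frac{(2/W)^\alpha}{1-\alpha}.
\label{fm}
\end{equation}
This holds for any real symmetric matrix that depends on these $V_x$ only as
additive diagonal terms. For a real symmetric matrix $X$ with eigenvalues $x_j$,
\begin{equation}
\det(1+iX)=\sum_Ii^{|I|}\det X_{II},\qquad
|\det(1+iX)|=\prod_j(1+x_j^2)^{1/2},\label{exp}
\end{equation}
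and the last product bounds every minor of $X$. Hence at real energy, for
$|U|=|U'|$ and averaging only over the potentials in $U\cup U'$,
\begin{equation}
\EE|\det G_{UU'}|^\alpha\le(1+c_\alpha)^{2|U|}.\label{fm2}
\end{equation}

Write $1/G_{xx}(E')=V_x-\bar V_x(E')$, where
$\bar V_x(E')=E'+\sum_{a,b\sim x}G^{(x)}_{ab}(E')$ does not depend on $V_x$. Let
$\bar H$ be $H$ with $V_x$ replaced by $\bar V_x(E')$. It has the eigenvalue $E'$,
with eigenvector proportional to $G(E')\delta_x$. Since
$\partial E_j/\partial V_x=\psi_j(x)^2$, a change of variables gives, for
$\Phi\ge0$,
\begin{equation}
\EE\sum_j\psi_j(x)^2\Phi(H,E_j)=
\int dE'\,\EE\big[\rho(\bar V_x(E'))\,\Phi(\bar H,E')\big].\label{palm}
\end{equation}
This contains Wegner's bounds \cite{wegner},
$\EE\sum_{E_j\in I}\psi_j(x)^2\le|I|/W$ and $\EE\xi(J)\le|J|/W$. They imply that
$\|G(E')\delta_x\|^2/N$ is tight. Indeed, there is a level within $\epsilon/N$ of
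$E'$ with probability at most $2\epsilon/W$, and the other levels contribute at
most $2/(W\epsilon)$ on average.

Next let $J$ have length $\delta$ and center $t$, and put $z=E+(t+i\delta)/N$. For
$x\ne y$ the $2\times2$ block of $G(z)$ has the form
$G_{\{x,y\}}=(\mathrm{diag}(V_x,V_y)-\sigma)^{-1}$, with $\sigma$ independent of
$V_x,V_y$. Let $\mathcal D=\det\im\sigma$, so that
$\det\im G_{\{x,y\}}=\mathcal D|\det G_{\{x,y\}}|^2$. Integration over
$V_x\in\mathbb R$ leaves $\pi\mathcal D$ divided by a quadratic in $V_y$ with
discriminant $-4\mathcal D(\mathcal D+|\sigma_{xy}|^2)$. Also
$1_J(t_j)\le(2\delta/N)\,\im(E_j-z)^{-1}$. Therefore, as in \cite{minami},
\begin{equation}
\EE\big[\xi(J)(\xi(J)-1)\big]\le\frac{4\delta^2}{N^2}\sum_{x\ne y}
\EE\det\im G_{\{x,y\}}
\le\frac{4\pi^2\delta^2}{W^2N^2}\sum_{x\ne y}
\EE\sqrt{\frac{\mathcal D}{\mathcal D+|\sigma_{xy}|^2}}\ .\label{min}
\end{equation}
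Bounding the square root by $1$ gives Minami's estimate.

We need three facts about the graph. It is the pairing model (a uniform matching
of $K+1$ half-edges per site) conditioned on being simple, an event whose
probability is bounded below \cite{boll}. The pairing model is connected with
probability tending to one, also when a bounded number of sites have degree $K$
\cite{fh}. Finally, for each $C$ there is an $\ell$ such that, with probability
tending to one,
\begin{equation}
\text{every connected subgraph with $v\le C\ln N$ sites has fewer than $v+\ell$
edges.}\label{sparse}
\end{equation}
To see this, choose a root, a spanning tree and $\ell+1$ further edges. The mean
number of violating subgraphs with $v$ sites is at most
$N2^{(K+1)v}(C'v^2/N)^{\ell+1}$, whose sum over $v$ tends to zero for large
$\ell$. Similarly, all but $o(N)$ sites have tree neighborhoods of any fixed
radius.

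The following lemma contains what we need to know about the infinite tree. Let
$D_n=(A_n)_{11}$. This is the determinant of the chain with diagonal
$\omega_1,\dots,\omega_n$ and hopping $-1$.

\stm{Lemma 1.}\emph{Real solutions exist, and each has the following properties.}

(i) \emph{$\PP(|g|>t)\le2/(Wt)$, the support of $p$ is $\mathbb R$, and the density
$q$ of $\omega$ is bounded below on compact sets.}

(ii) \emph{$\EE\|A_n\|^{-1}\le\EE|D_n|^{-\alpha}\le C_\alpha\lambda^{\alpha n}$.}

(iii) \emph{If $K\lambda>1$, then
$K^n\inf_{\|e\|=1}\PP(\|A_ne\|<1)\to\infty$.}

\prf The tail bound follows by averaging over $V$ in Eq.~(\ref{cav}). The laws
obeying it form a compact convex set on which (\ref{cav}) acts continuously, so
Schauder's theorem gives a solution. The closure of the support of $p$ in the
circle $\mathbb R\cup\{\infty\}$ is mapped into itself by $x\mapsto1/(v-E-Kx)$ for
each $|v|<W/2$. For an interval of such $v$ we have $|v-E|<2\sqrt K$. The map is
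then conjugate to a rotation, by an irrational angle for some $v$. So the support
is everything. Consequently
$q(x)=W^{-1}\PP(|x+E+g_1+\dots+g_{K-1}|<W/2)$ is positive and lower
semicontinuous, which proves (i).

For (ii), the first inequality follows from $|D_n|\le\|A_n\|$ and $\|A_n\|\ge1$.
Write $\omega=V-\sigma$. Averaging over $V$ gives
$\EE_V|a\omega+b|^{-\alpha}\le C(1+|\sigma|)^\alpha\|(a,b)\|^{-\alpha}$, and
$\EE|\sigma|^\alpha<\infty$ by (i). Now
$D_{n+2}=(\omega_{n+2},-1)A(\omega_1,1)^T$, with $A$ an independent copy of $A_n$.
Apply the last bound to $\omega_{n+2}$. Then apply it to $\omega_1$, after
projecting on the leading left singular vector of $A$. This gives
$\EE|D_{n+2}|^{-\alpha}\le C\EE\|A_n\|^{-\alpha}
\le C(\EE\|A_n\|^{-1})^\alpha\le C\lambda^{\alpha n}$.

For (iii), write $A_je=(d_j,d_{j-1})^T$, so that $d_j=\omega_jd_{j-1}-d_{j-2}$. All
the following bounds are uniform in $e$. By (i), $c\le|d_1|\le C$ with
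probability at least $c$. Hence $(d_3,d_2)$ has a density $f$ bounded below on
compact subsets of $\{d_2\ne0\}$. The density of $(d_4,d_3)$ at $(a,b)$ is
$\int q(\omega)f(b,\omega b-a)\,d\omega$, which is bounded below on the annulus
$1/4<\|x\|<1/2$. A matrix $A$ of determinant one satisfies $\|Ax\|<1$ for each $x$
in the annulus within an angle $\|A\|^{-1}$ of its most contracted direction.
Thus $\PP(\|A_{n+4}e\|<1)\ge c\,\EE\|A_n\|^{-1}$.\eop

Both cases of the theorem occur. By (ii) and Eq.~(\ref{fm}),
$\lambda\le c_\alpha$. Taking $1-\alpha=1/\ln(W/2)$ gives
$\Lambda\le(2eK/W)\ln(W/2)$ for $W>2e$, so that $\Lambda<1$ for $K=2$ and
$W\ge30$. On the other hand $\lambda\ge\EE\|A_1\|^{-1}\ge\EE(1+|\omega|)^{-1}$.
Markov's inequality with $\alpha=3/4$ gives
$\PP(|g_1+\dots+g_{K-1}|>W/4)\le20KW^{-3/2}$. So at $E=0$,
$\Lambda\ge(2K/W)\ln(1+W/4)\,(1-20KW^{-3/2})$, which exceeds one for
$K\le W\le K\ln K$ and large $K$.

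We now treat the localized side. Fix $p$, $\alpha$ and $\theta$ with
$K\lambda(p)^\alpha<\theta<1$. The first step is to show that a deep enough branch
screens whatever lies beyond it.

Let $X$ be a set of sites and let $|E'-E|\le1$. For $x\in X$ let $b_x$ be the
indicator vector of its neighbors outside $X$. Put $R=G^{(X)}(E')$ and
$\Sigma_{xx'}=\langle b_x,Rb_{x'}\rangle$. Call $Y\subset X$ \emph{regular} if the
outside neighbors of its sites are the roots, at depth $0$, of disjoint full
$K$-ary trees of depth $r+1$ lying outside $X$. We call these trees branches.

Let $\hat V_v$ be $V_v-(E'-E)$ reduced modulo $W$ into $[-W/2,W/2]$. It has density
$\rho$, and $\hat V_v-E=V_v-E'$ except with probability $|E'-E|/W$. Place
independent auxiliary fields $g_v$ with law $p$ at depth $r\ge1$ of each branch.
Define $g_v$ at smaller depths by Eq.~(\ref{cav}), using $\hat V$. The auxiliary
fields and the potentials at depths less than $r$ in the branches of $x$ are the
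\emph{branch data} of $x$.

For $v$ at depth at most $r$ in a branch of $x$, let $u_x(v)$ be the product of
the fields from the root to $v$ inclusive. Set $u_x=0$ elsewhere. At depths $r$
and $r+1$ put $\bar f_x(v)=(W+|E|+1)|u_x(v)|+|u_x(\text{parent of }v)|$. Call $x$
\emph{fine} if $\sum_v\bar f_x(v)^\alpha\le\tau$, and if $\hat V-E=V-E'$ at all
depths less than $r$ in its branches. This depends only on the branch data.

\stm{Lemma 2.}\emph{A site of $Y$ fails to be fine with probability at most
$C\theta^r/\tau+CK^r|E'-E|$. If all sites of $Y$ are fine, then
$\Sigma_{YY}=\mathrm{diag}(\Gamma_x)+\Delta$, where $\Gamma_x$ is the sum of the
fields at the roots of the branches of $x$. Averaging only over the potentials at
depths $r$ and $r+1$, we have $\EE|\Delta_{xx}|^\alpha\le C\tau^2$ and, for
$\kappa>0$,
\begin{equation}
\EE|\det(1+i\Delta/\kappa)|^\alpha\le(1+C\tau^2\kappa^{-\alpha})^{|Y|}.
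\label{screen}
\end{equation}
The constants do not depend on $r$, $\tau$, $\kappa$ or the rest of the graph.}

\prf For $v$ at depth $j\le r$, $u_x(v)$ is distributed as the inverse determinant
of a chain of $j+1$ sites whose last site carries $K$ fields. Averaging over the
last potential gives
$\EE|u_x(v)|^\alpha\le c_\alpha\EE|D_j|^{-\alpha}\le C\lambda^{\alpha j}$. Hence
$\EE\sum_v\bar f_x(v)^\alpha\le C\theta^r$, which proves the first claim.

For a fine $x$, Eq.~(\ref{cav}) gives $(H^{(X)}-E')u_x=b_x+f_x$, where $f_x$ is
supported at depths $r,r+1$ and $|f_x|\le\bar f_x$. So $Rb_x=u_x-Rf_x$, and
\[
\Delta_{xx'}=\Delta'_{xx'}-\delta_{xx'}\langle u_x,f_x\rangle,\qquad
\Delta'_{xx'}=\langle f_x,Rf_{x'}\rangle,\qquad
|\langle u_x,f_x\rangle|^\alpha\le\tau^2 .
\]
The $f_x$ have disjoint supports, and the $\bar f_x$ do not depend on the averaged
potentials. The Cauchy--Binet formula and Eq.~(\ref{fm2}) therefore give
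$\EE|\det\Delta'_{II}|^\alpha\le[\tau^2(1+c_\alpha)^2]^{|I|}$. Insert this in
\[
\det(1+i\Delta/\kappa)=\sum_{I\subset Y}(i/\kappa)^{|I|}\det\Delta'_{II}
\prod_{x\in Y\setminus I}\big(1-i\langle u_x,f_x\rangle/\kappa\big)
\]
to obtain (\ref{screen}).\eop

For a self-avoiding path $\gamma$ with $k$ sites put
$F_z(\gamma)=\det G_{\gamma\gamma}(z)$. The next lemma shows that loops do not
spoil the decay of this amplitude.

\stm{Lemma 3.}\emph{For each $C_1$ there is a $C$ such that, with probability
tending to one over the graph, every self-avoiding path with $k\le C_1\ln N$
sites satisfies $\EE|F_z(\gamma)|^\alpha\le C(\theta/K)^k$ at $z=E+i/N$. The
average is over the potentials.}

\prf We first work at a real energy $E'$ with $|E'-E|\le\delta$. The parameters
$n,\epsilon,\kappa,\tau,r,\delta$ will be fixed in this order, independently of
$N$.

Take the subgraph induced on the sites within distance $r+2$ of $\gamma$. Extend
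$\gamma$ to a spanning tree of it by breadth-first search. By (\ref{sparse}) at
most $\ell$ edges are left over, and each touches the subtrees hanging from at
most two sites of $\gamma$. Discard these sites and the two ends of $\gamma$. The
remaining sites form a regular subset of $X=\gamma$, and each has $K-1$ branches.

Cut $\gamma$ into blocks of $n$ consecutive sites, separated by single sites. Keep
the $m$ complete blocks that contain no discarded site, and let $Z_0$ be the rest
of $\gamma$. Then $m\ge k/(n+1)-C$ and $|Z_0|\le m+C$. For a block $b$, let $S_b$
be the chain with diagonal $\hat V_x-E-\Gamma_x$ and hopping $-1$. Its determinant
is distributed as $D_n$. Call $b$ \emph{good} if its sites are fine, if
$\hat V-E=V-E'$ on $b$, and if $|\det S_b|\ge\epsilon$. Let $\beta$ be the
probability that a block is not good. Different blocks use independent variables.

We sum over the choices of the set of good blocks. For one choice let $Y$ be their
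union and $Z=\gamma\setminus Y$. Let $S=(G_{\gamma\gamma}^{-1})_{YY}$, which does
not depend on the potentials in $Z$. Jacobi's identity gives
$F_{E'}(\gamma)=\det G_{ZZ}/\det S$. By Lemma 2, $S=S_0-\Delta$, where $S_0$ is the
direct sum of the good $S_b$, and $\Delta$ does not depend on the potentials on
$\gamma$.

For real symmetric $P,P'$, write $1+PP'=(1,\kappa P)(1,P'/\kappa)^T$. The
Cauchy--Binet formula and the Cauchy--Schwarz inequality then give
$|\det(1+PP')|\le|\det(1+i\kappa P)|\,|\det(1+iP'/\kappa)|$. Since
$S_0=S(1+S^{-1}\Delta)$, we obtain
\begin{equation}
|F_{E'}(\gamma)|\le|\det G_{ZZ}|\;
\frac{|\det(1+i\kappa S^{-1})|}{\prod_{b\subset Y}|\det S_b|}\;
|\det(1+i\Delta/\kappa)|.\label{key}
\end{equation}
We raise this to the power $\alpha$ and average the three factors in turn.

First average over the potentials in $Z$. Fix $\alpha'\in(\alpha,1)$, and put
$c_*=\max(1,c_{\alpha'})$ and $\zeta=1-\alpha/\alpha'$. By H\"older's inequality
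and (\ref{fm}), the first factor, restricted to the event that the blocks in $Z$
are not good, contributes at most $c_*^{|Z|}\prod_{b\subset Z}\beta_b^\zeta$. Here
$\beta_b$ is the probability that $b$ is not good given its branch data, so
$\EE\beta_b^\zeta\le\beta^\zeta$.

Second, average over the potentials in $Y$. Expand $\det(1+i\kappa S^{-1})$ by
(\ref{exp}). In the term indexed by $I$, bound $|\det S_b|^{-1}$ by
$\epsilon^{-1}$ for the blocks that meet $I$, and apply (\ref{fm}) to
$\det(S^{-1})_{II}$. The second factor contributes at most
$\prod_{b\subset Y}(a_b+\epsilon^{-\alpha}[(1+c_\alpha\kappa^\alpha)^n-1])$, where
$a_b$ is the mean of $|\det S_b|^{-\alpha}$ given the branch data.

Third, apply (\ref{screen}) to the last factor. What remains is a product over
blocks of functions of their branch data. Average over these data and sum over
$Y$. With $a=\EE|D_n|^{-\alpha}$, the result is
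\begin{equation}
\EE|F_{E'}(\gamma)|^\alpha\le c_*^{|Z_0|}\Big\{c_*^n\beta^\zeta+
\big(a+\epsilon^{-\alpha}[(1+c_\alpha\kappa^\alpha)^n-1]\big)
(1+C\tau^2\kappa^{-\alpha})^n\Big\}^m .\label{blocks}
\end{equation}

By Lemma 1(ii) we can fix $n$ with $3c_*a\le(\theta/K)^{n+1}$. Let
$c_*^n\beta_0^\zeta=a$, and fix $\epsilon$ with
$\PP(|D_n|<\epsilon)\le\beta_0/2$. Fix $\kappa$ and then $\tau$ so small that the
second term in braces is at most $2a$. By Lemma 2 we can then fix $r$ and $\delta$
so that $\beta\le\beta_0$. Now (\ref{blocks}) is at most $C(\theta/K)^k$.

Let $B(E')$ denote this bound for $|E'-E|\le\delta$, and the bound $c_\alpha^k$
otherwise. The function $F_z$ is a ratio of polynomials with real roots. So
$\ln|F_z|=\int\ln|F_{E'}|\,d\mu(E')$, where $\mu$ is the Cauchy law with center
$E$ and width $1/N$. Jensen's inequality gives
$|F_z|^\alpha\exp(-\int\ln B\,d\mu)\le\int|F_{E'}|^\alpha B^{-1}d\mu$, whose mean
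is at most one. Since $k\,\mu(|E'-E|>\delta)\to0$, the lemma follows.\eop

To obtain Poisson statistics, we fix a sequence of graphs that satisfy Lemma 3 and
in which all but $o(N)$ sites have tree neighborhoods. Iterating
$G\delta_x=G_{xx}(\delta_x+\sum_{a\sim x}G^{(x)}\delta_a)$ expresses
$G(z)\delta_x$ as the sum of $F_z(\gamma)\delta_{\mathrm{end}(\gamma)}$ over the
self-avoiding paths from $x$ with at most $k_0$ sites, plus a remainder. At
$z=E+i/N$ the remainder has norm at most
$(K+1)N\sum_{|\gamma|=k_0}|F_z(\gamma)|$. There are at most $2K^{k-1}$ paths with
$k$ sites. Taking $k_0=\lceil2\ln N/\ln(1/\theta)\rceil$, we find, uniformly in
$x$,
\begin{equation}
\EE\|G(z)\delta_x\|^\alpha\le C,\qquad
\EE\Big(\sum_{\mathrm{dist}(x,y)>L}|G_{xy}(z)|^2\Big)^{\alpha/2}
\le C\theta^L+o(1).\label{tail}
\end{equation}

Let $P_T$ project on the states with $|t_j|\le T$. Then
$N\|P_T\delta_x\|\le(T+1)\|P_TG(z)\delta_x\|$. The part of $G(z)\delta_x$ beyond
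distance $L$ is small by (\ref{tail}). The part within distance $L$ has a bounded
number of tight entries, and $\EE\|P_T\delta_y\|^2\le2T/(WN)$ for each $y$. Hence
\begin{equation}
N\|P_T\delta_x\|\to0\quad\text{in probability.}\label{small}
\end{equation}

Let $f\ge0$ be continuous and supported in $(-T,T)$, and put
$\mathcal L(\mu)=\EE\exp(-\mu\sum_jf(t_j))$ for $0\le\mu\le1$. Insert
$\sum_x\psi_j(x)^2=1$ in the derivative and use (\ref{palm}), with $E'=E+t/N$:
\begin{equation}
-\mathcal L'(\mu)=\int dt\,f(t)e^{-\mu f(t)}\frac1N\sum_x
\EE\Big[\rho(\bar V_x(E'))\,e^{-\mu\sum_k'f(\bar t_k)}\Big].\label{ode}
\end{equation}
The primed sum runs over the rescaled levels of $\bar H$ other than $t$.

If $\rho(\bar V_x)\ne0$, then $\|(\bar H-E_j)\psi_j\|\le W|\psi_j(x)|$. By
(\ref{small}), each $t_j$ in the window is therefore within $o(1)$ of a level of
$\bar H$. By the Wegner and Minami estimates, the distances of these $t_j$ from
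each other, from $t$ and from $\pm T$ are bounded below in probability. So these
levels of $\bar H$ are distinct, lie in the window, and differ from $t$. Together
with $t$ they exhaust the window, because a rank-one perturbation adds at most one
level to an interval. We may thus replace the primed sum by $\sum_jf(t_j)$, which
does not depend on $x$.

Now apply Lemma 2 with $X=Y=\{x\}$, using independent auxiliary fields for
different $x$. For small $\tau$ and large $r$, it shows that $\bar V_x(E')$ is
close in probability to $E+\Gamma_x$. The sum $\Gamma_x$ of $K+1$ fields has no
atoms, and is independent of $\Gamma_{x'}$ when $\mathrm{dist}(x,x')>2r+2$. So
$N^{-1}\sum_x\rho(\bar V_x(E'))\to\mathcal N$ in the mean. This limit is positive
by Lemma 1(i). Equation (\ref{ode}) becomes
$-\mathcal L'=\mathcal N\mathcal L\int fe^{-\mu f}dt+o(1)$, with a bounded error.
Hence $\mathcal L(1)\to\exp[-\mathcal N\int(1-e^{-f})dt]$, which is the Laplace
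functional of the Poisson process. This proves the statement about the levels in
(a).

We turn to the metallic side. By Eq.~(\ref{min}), level repulsion will follow if
the Green function between two random sites does not vanish as $N\to\infty$. If it
did vanish, the amplitude $v$ of a wave from a distant source would obey the tree
recursion
\begin{equation}
g=\frac1{V-E-\sum_{i=1}^Kg_i},\qquad v=g\sum_{i=1}^Kv_i .\label{rec}
\end{equation}
We first exclude its bounded stationary solutions.

\stm{Lemma 4.}\emph{Suppose that a law $\pi$ of $(g,v)$ is reproduced by
(\ref{rec}) with independent inputs, and that $|v|\le\sqrt{1+g^2}$ almost surely.
Then $v=0$ almost surely.}

\prf The law of $g$ is a real solution. Put $\chi(g)=\mathrm{Var}(v|g)$,
$w=\sum v_i$ and $\sigma=\sum g_i$. Write $1/g=\omega-g_1$, with $\omega$
independent of $g_1$. Given $V$ and the $g_i$, the variance of $w$ is
$\sum\chi(g_i)$, and $w^2\le1+(\omega-g_1)^2$. As $q>0$, it follows that
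$\chi\le1$. Conditioning on more variables reduces the mean variance, so
$1\ge\chi(g)\ge g^2\,\EE[\chi(g_1)|g]$. Therefore
$\EE[\chi(g_1);|\omega-g_1|<\epsilon]\le\epsilon^2$. By Lemma 1(i) the left side is
at least $c\epsilon$ unless $\chi=0$ almost surely.

So $v$ is a function of $g$, and $w=v/g=\phi(V-E-\sigma)$ for some function
$\phi$. Since $V$ is independent of $(\sigma,w)$, for almost every $\sigma$ the
function $\phi$ is almost everywhere constant on the interval of length $W$
centered at $-E-\sigma$. These centers are dense, so $\phi$ equals a single
constant $a$ almost everywhere. Then $w=a$ and $v=ag$. The latter gives
$w=a\sigma$, which forces $a=0$.\eop

\stm{Lemma 5.}\emph{Let $\Lambda>1$, and let $x,y$ be independent uniformly chosen
sites. For every $T$,}
\[
\lim_{\epsilon\to0}\ \limsup_{N\to\infty}\ \sup_{|t|\le T}\
\PP\big(|G_{xy}(E+t/N)|<\epsilon\big)=0 .
\]

\prf It suffices to show, in the pairing model, that no limit law of $G_{xy}$ along
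a sequence of energies tending to $E$ has an atom at zero. All Green functions
below are taken at these energies.

An \emph{$M$-graph} is a uniformly random configuration in which an ordered list
of $M$ half-edges is left unpaired and the others are matched. Let
$a_1,\dots,a_M$ be the sites of the listed half-edges. They are distinct with
probability tending to one, and the law is invariant under permutations of the
list. Suppose that we delete a fixed number of generations of the tree growing
from some $a_i$, or from a random site. Up to an event of vanishing probability,
what remains is again such a graph. The half-edges freed by the deletion join the
list, and we call their sites \emph{leaves}.

For fixed $M$ we let $N\to\infty$ along a subsequence on which the quantities
under consideration converge jointly in law. By Skorokhod's theorem we may regard
the convergence as almost sure. Only afterwards do we let $M\to\infty$.

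For a set $U$ of bounded size,
$G_{UU}=(\mathrm{diag}(V_U)-\sigma)^{-1}$, where $\sigma$ is independent of $V_U$
and is tight by (\ref{fm2}). The same representation holds in the limit. Say that
two sites of $U$ are \emph{linked} if they are joined by a chain of nonzero
off-diagonal entries of the limiting $\sigma$. The limiting $G_{ab}$ is zero if
$a,b$ are not linked, and is almost surely nonzero if they are. Indeed, take a
shortest chain from $a$ to $b$. In the cofactor, the product of the potentials off
this chain has as its coefficient, up to sign, the product of the entries along
the chain.

Restoring a deleted tree adds its sites to $U$ and its edges to $\sigma$. It thus
links all its sites and leaves together, and has no other effect on the links.
Call a listed site \emph{isolated} if it is linked to no other listed site, and
let $Q$ be the fraction of isolated sites.

It is enough to prove that $\EE Q\to0$ as $M\to\infty$, for all such limits. To see
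this, delete $y$ and a large ball around $x$. This leaves an $M$-graph with $M$
large. A given neighbor of $y$ is isolated with probability $\EE Q$. If it is not
isolated, then by symmetry it is linked to a leaf of the ball, except with
probability at most $K/(M-1)$. In that case $x$ and $y$ are linked in the original
graph.

Suppose, then, that $\EE Q\ge c>0$ along a sequence $M\to\infty$. We shall compare
the full $M$-graph with the \emph{reduced} graph obtained by deleting $n$
generations starting with $a_1$. Its list consists of $a_2,\dots,a_M$ and $K^n$
leaves. By a diagonal choice of subsequence we treat all $n$ at once. Each of
$a_2,\dots,a_M$ is isolated in both graphs or in neither.

Take $n=1$. If $a_1$ is isolated, then either all $K$ leaves are isolated in the
reduced graph, or some leaf is linked to other leaves and to nothing else. By
symmetry these events have probabilities $\EE Q^K+O(1/M)$ and $O(1/M)$. So
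$\EE(Q-Q^K)=O(1/M)$, and every limit of $Q$ as $M\to\infty$ takes only the values
$0$ and $1$.

Now choose a uniformly random source site $y$. Give each listed site the variables
\[
g_i=G_{a_ia_i},\qquad v_i=G_{a_iy},\qquad h_i=|v_i|/\sqrt{1+g_i^2}.
\]
We call $h_i$ its height. With probability tending to one the graph is connected,
and then $v_i\ne0$ by the cofactor argument above. The $v_i$ may tend to zero, so
we include their signs and their ratios $|v_i/v_j|\in[0,\infty]$ among the
converging quantities. Let $h_*$ be the largest height of an isolated site. Select
a site that attains it, breaking ties at random. If no site is isolated, select
any site at random. Let $\pi_M$ put mass $1/M$ at $(g_i,v_i/h_*)$ for each
isolated site. These measures are tight by (\ref{fm}). Along a subsequence,
$(Q,\pi_M)$ for the full graph converges in law to some $(Q,\pi)$, and
$\PP(Q=1)\ge c$.

Consider the event that all $K^n$ leaves are isolated in the reduced graph. Then
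$a_1$ is isolated in the full graph. By the resolvent identity, restoring the tree
changes the $v_j$ of another isolated site by a finite sum of terms
$G_{a_jb}\,G^{\rm full}_{uu'}\,G_{b'y}$. Here $b,b'$ are leaves and $u,u'$ are
their neighbors in the tree. The first factor tends to zero and the second is
tight. The third is tight in units of the reduced $h_*$. So in these units $v_j$
is unchanged in the limit $N\to\infty$, and likewise $g_j$ is unchanged. The
entries between distinct leaves also vanish in the limit. Hence $(g_1,v_1)$ is
obtained from the variables of the leaves by iterating (\ref{rec}), with
potentials independent of the reduced graph.

On $Q=1$ this event has probability tending to one as $M\to\infty$. Also, the
selected site is a leaf in the reduced graph, or is $a_1$ in the full graph, with
probability only $O(1/M)$. Apart from these exceptions the two graphs have the same
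$h_*$, and their empirical measures differ by $O(1/M)$. So for every $n$ the
reduced graph has the same limit $(Q,\pi)$ on $Q=1$. Given $\pi$, its leaves are
asymptotically independent samples from $\pi$.

For $n=1$ it follows that, given $\pi$, the pair $(g_1,v_1/h_*)$ has the law
produced from $\pi$ by (\ref{rec}). By permutation symmetry in the full graph it
also has the law $\pi$. Lemma 4 now shows that on $Q=1$ we have
$\pi=p\otimes\delta_0$, where $p$ is a possibly random real solution.

Finally take any $n$, and condition the reduced graph on a given leaf being the
selected site. This has probability $1/(M-1+K^n)$, and does not change the law of
the empirical measure. The other leaves are still sampled uniformly from the
remaining sites, so on $Q=1$ they have the limiting law $p\otimes\delta_0$.

Number the path from the selected leaf to $a_1$ by $j=0,\dots,n$, and let
$g^{(j)},v^{(j)}$ be the variables on it. Equation (\ref{rec}) reads
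$g^{(j)}=1/(\omega_j-g^{(j-1)})$ and $v^{(j)}=g^{(j)}(v^{(j-1)}+w_j)$, where $w_j$
comes from the side branches. As $M\to\infty$, $w_j/h_*\to0$, and given $p$ the
$\omega_j$ become independent with the law used in (\ref{Lam}). Let $e$ be the unit
vector along $(1,g^{(0)})$. Then $A_je=d_j(1,g^{(j)})^T$ with
$d_j=d_{j-1}/g^{(j)}$, and $d_jv^{(j)}=d_{j-1}v^{(j-1)}+d_{j-1}w_j$. Since
$|d_0v^{(0)}|=h_*$, the height of $a_1$ satisfies
\[
\frac{h_1}{h_*}=\frac{|\pm1+\sum_{j=1}^nd_{j-1}w_j/h_*|}{\|A_ne\|}
=\frac{1+o(1)}{\|A_ne\|}.
\]
If this exceeds one, $a_1$ is strictly the highest isolated site of the full
graph. By symmetry that event has probability at most $1/M$. The $K^n$ choices of
the selected leaf are disjoint events. Summing over them, multiplying by $M$ and
letting $M\to\infty$, we obtain
\begin{equation}
1\ge\EE\Big[1_{\{Q=1\}}\,K^n\inf_{\|e\|=1}\PP_p\big(\|A_ne\|<1\big)\Big]
\qquad\text{for every }n.
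\end{equation}
Since $\Lambda>1$, Lemma 1(iii) applies to every $p$. Fatou's lemma then gives
$\PP(Q=1)=0$, a contradiction.\eop

We can now bound the square root in Eq.~(\ref{min}). Let $E'=E+t/N$. We have
$\sigma_{xy}(E')=G_{xy}(E')/\det G_{\{x,y\}}(E')$, whose modulus is bounded below
in probability by Lemma 5 and (\ref{fm}). The resolvent identity gives
\[
\|\sigma(z)-\sigma(E')\|\le\frac\delta N\Big(1+C\sum_{a}
\|G^{(x,y)}(E')\delta_a\|^2\Big),
\]
where $a$ runs over the remaining neighbors of $x$ and $y$. The right side is
$\delta$ times a tight variable. Since $\sigma(E')$ is real, $\mathcal D$ tends to
zero in probability as $\delta\to0$, uniformly in $N$, while $|\sigma_{xy}(z)|$
stays bounded below. This proves (\ref{rep}).

Lemma 5 also shows that $\sum_jt_j^{-2}=N^{-2}\sum_{x,y}G_{xy}(E)^2$ is bounded
below in probability. By Wegner's bound the levels with $|t_j|>T$ contribute at
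most $2/(WT)$ on average. So for large $T$ the window contains a level with
probability close to one, as claimed in (b).

It remains to examine the eigenvectors. Equation (\ref{palm}) gives
\begin{equation}
m_N(B)\le\frac1W\int_{-T}^Tdt\,\frac1N\sum_x
\PP\Big(\frac{G_{xx}(E')^2}{\|G(E')\delta_x\|^2}\in B,\ \
|G_{xx}(E')|\ge\frac1W\Big),\qquad E'=E+t/N .\label{ipr}
\end{equation}
For $\Lambda<1$ we have
$\|G(E')\delta_x\|\le\|G(E+i/N)\delta_x\|\,(1+(T+1)/\min_j|t_j-t|)$. This is tight
by (\ref{tail}) and Wegner's bound, so the ratio in (\ref{ipr}) is bounded below
in probability. For $\Lambda>1$, Lemma 5 shows that $\|G(E')\delta_x\|^2/N$ is
bounded below in probability, while $G_{xx}$ is tight. So $N$ times the ratio is
tight. Dominated convergence gives the two statements about $m_N$, and completes
the proof of the theorem.

These statements can be expressed through the inverse participation ratio
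$I_j=\sum_x\psi_j(x)^4$. For $\Lambda<1$ nearly all the weight of a state in the
window lies on a bounded number of sites, and $I_j$ is of order one. For
$\Lambda>1$ nearly all the weight lies on sites with intensity $O(1/N)$. Then
$I_j\to0$, and every set of $o(N)$ sites carries a vanishing weight. We do not
prove the finer estimate $I_j=O(1/N)$.

To conclude, the levels of a random regular graph are Poissonian when $\Lambda<1$
and repel when $\Lambda>1$, for every branching number and every strength of box
disorder. An intermediate phase with Poisson statistics, or with states confined
to a vanishing fraction of the sites, is excluded wherever $\Lambda>1$. If one
accepts the numerical solution of the tree criterion for $K=2$ \cite{tm}, the
spectral transition at the band center is therefore at $W\approx18.17$, and
crossings seen at smaller disorder are finite-size effects, as argued in
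\cite{tms}. That numerical value is not used in the proofs. We have not shown that
$\Lambda$ crosses one only once as $W$ varies. The statistics at $\Lambda=1$, the
value $\nu=1/2$, and the full Wigner--Dyson law beyond weak disorder also remain
to be proved.

\end{document}
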